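\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
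\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\length}{length}
\newcommand{\topic}[1]{\medskip\noindent\textbf{#1.}}

\title[Optimal exponents in Faltings' isogeny theorem]{Faltings' Isogeny Theorem with Optimal Exponents,\\ and for Arbitrary Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We strengthen Faltings' isogeny theorem in two ways. First, we find the optimal dependence on the ground field. Fix an abelian variety of dimension $g$ over a number field. Over an extension of degree $D$, the Hom theorem and semisimplicity hold with finite coefficients up to an error $O(D^{1+\varepsilon})$, and minimal isogenies have degree $O(D^{g+\varepsilon})$. The best previous exponent for the degree was $2g^2$. Second, we prove the $\ell$-adic theorem for algebraic points of every adjoint Shimura variety, including those which are not of abelian type.
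\end{abstract}

\maketitle

\section{Introduction}

In \cite{Fal83}, Faltings proved for an abelian variety $A$ over a number field $K$ that $\End_K(A)\otimes\Z_\ell=\End_{\Gal_K}(T_\ell A)$, that $V_\ell A$ is semisimple, and that the $K$-isogeny class of $A$ is finite. Xie and Yang \cite{XY26} recently reproved these statements by equidistribution, together with their versions modulo almost all primes, the latter in an appendix with Yap.

Masser and W\"ustholz \cite{MW93,MW95} made the theorem quantitative. The best general bound is due to Gaudron and R\'emond \cite{GR23}. If $B$ is isogenous to $A$ over a number field $L$ and $g=\dim A$, then there is an isogeny between them of degree at most
\[
\Big((7g)^{8g^2}\,[L:\Q]\,\max\big(1,\log[L:\Q],h_F(A)\big)\Big)^{2g^2}.
\]
When $A$ is fixed and $D=[L:K]$ grows, this is of order $(D\log D)^{2g^2}$. Our first theorem gives the true exponents.

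\begin{theorem}\label{thm:optimal}
Let $A$ be an abelian variety of dimension $g\ge1$ over a number field $K$, and let $\varepsilon>0$. There is a constant $c=c(A,K,\varepsilon)$ such that for every finite extension $L/K$, of degree $D$, there is a positive integer $n\le cD^{1+\varepsilon}$ with the following properties.
\begin{enumerate}[label=\upshape(\alph*)]
\item For every $m\ge1$, the cokernel of $\End_L(A)\to\End_{\Gal_L}(A[m])$ is killed by $n$.
\item For every prime $\ell\nmid n$, the $\Gal_L$-module $A[\ell]$ is semisimple.
\end{enumerate}
Moreover:
\begin{enumerate}[label=\upshape(\alph*),resume]
\item If $B$ is an abelian variety over $L$ which is $L$-isogenous to $A$, then there are $L$-isogenies $A\to B$ and $B\to A$ of degree at most $cD^{g+\varepsilon}$.
\end{enumerate}
For every $g$, none of the three exponents can be lowered, and in {\upshape(a)} and {\upshape(c)} the $\varepsilon$ cannot be removed.
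\end{theorem}

We do not assume the Mumford--Tate conjecture or any form of the Riemann hypothesis. Applied to $A\times A'$, part (a) gives the same bound for homomorphisms $A\to A'$.

Our second theorem removes the abelian variety from Faltings' statement. Let $(G,X)$ be a Shimura datum with $G$ adjoint, and put $\fg=\Lie G$. Let $\cK\subseteq G(\A_f)$ be a neat compact open subgroup, and let $x=[h,1]$ be a point of $\Sh_\cK(G,X)$ over a number field $K\subseteq\mathbb C$. Galois acts on the point $[h,1]$ at infinite level through a homomorphism $\rho_x:\Gal_K\to\cK$. Let $M\subseteq G$ be the Mumford--Tate group of $h$. After enlarging $K$, the image of $\rho_x$ lies in $M(\A_f)$ \cite{UY13}, and we assume that this is so.

\begin{theorem}\label{thm:shimura}
Let $\ell$ be any prime.
\begin{enumerate}[label=\upshape(\alph*)]
\item The natural map $\fg^M\otimes\Q_\ell\to(\fg\otimes\Q_\ell)^{\Gal_K}$ is an isomorphism. In other words, the Tate classes in $\fg\otimes\Q_\ell$ are spanned by Hodge classes.
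\item The action of $\Gal_K$ on every representation of $G_{\Q_\ell}$ is semisimple.
\end{enumerate}
\end{theorem}

For the point of a Siegel modular variety given by $A^2$, the representation $\fg$ has $\End(H_1(A,\Q))$ as a direct summand, and we recover Faltings' Hom and semisimplicity theorems. The new cases are the types $E_6$, $E_7$ and mixed $D_n$. Semisimplicity and the description of the centralizer are hypotheses in the work of Richard and Yafaev \cite{RY21b}, who verify them in abelian type using Faltings' theorem. Over finite fields, semisimplicity for exceptional types is a theorem of Bakker, Shankar and Tsimerman \cite{BST24}.

\begin{corollary}\label{cor:special}
An algebraic point $x$ of $\Sh_\cK(G,X)$ is special if and only if its $\ell$-adic Galois image is virtually solvable for some prime $\ell$.
\end{corollary}

Both theorems fall short of what one would like. The constant in Theorem~\ref{thm:optimal} is not explicit. In particular we do not show that it is polynomial in $h_F(A)$, so the bound of \cite{GR23} remains the best one when $A$ varies. Theorem~\ref{thm:shimura} determines only the identity component of the centralizer of Galois in $G$. It does not show that two points with conjugate Galois representations lie in one Hecke orbit.

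\topic{Notation and conventions} We write $TA=\prod_\ell T_\ell A$, and $\rho=(\rho_\ell)$ for the Galois action on it. For an extension $L/K$, we write $R_L=\prod_\ell R_{L,\ell}$, where $R_{L,\ell}$ is the $\Z_\ell$-span of $\rho_\ell(\Gal_L)$ in $\End(T_\ell A)$. Algebras are unital. The number of prime factors of $n$ is $\omega(n)$. If $H$ is an algebraic group over $\Q_\ell$ and $\fh\subseteq\Lie H$ is a lattice, then $\vol_\fh$ is the Haar measure on $H(\Q_\ell)$ given by a generator of $\bigwedge^{\dim H}\fh^\vee$.

\section{Conceptual remarks}

We explain here where the two theorems come from and what we borrow. Nothing in this section is needed for the proofs.

\topic{From groups to algebras} All three parts of Theorem~\ref{thm:optimal} are governed by the inclusion of algebras $R_L\subseteq R_K$, whereas the degree $D$ measures an inclusion of groups. A volume estimate in the style of Serre and Oesterl\'e \cite{Oes82} shows that the index of the Lie algebras is at most about $D$. Lower bounds for orbits in terms of Lie algebras also appear in \cite{RY21a}. Similar orbit counts give optimal bounds for torsion points \cite{LLZ25}.

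The difficulty is to pass from a Lie algebra to the associative algebra it generates. Each letter in a word may cost a factor $D$, and words can be long. This loss is real for a general representation. For example, on $\Sym^k$ of the standard representation of $\GL_2$, a Borel subgroup modulo $\ell$ has index $\ell+1$ and fixes a lattice with elementary divisors $1,\ell,\dots,\ell^k$.

\topic{Quadratic generators} Tate modules behave better. By a theorem of Pink, their Lie algebras are spanned by operators with $X^2=X$ or $X^2=0$. We show that every direction in the Lie algebra then has to be paid for at most once, and at most half a time on average. These two facts give the exponents $1$ and $g=\frac12\cdot2g$. The quadratic operators need not be adapted to the subgroup $\Gal_L$, and Lemma~\ref{lem:graded} deals with this.

\topic{Parabolic subgroups} Theorem~\ref{thm:shimura} follows Faltings' original strategy, with a Galois-stable parabolic subgroup in place of a Galois-stable subspace. Such a subgroup produces a sequence of rational Hecke translates of bounded height. The local norms come from $p$-adic Hodge theory, as in the heights of Kato and Koshikawa \cite{Kos15} and of Pila, Shankar and Tsimerman \cite{PST21}. Purity comes from Lafforgue's theorem. To reach parabolic subgroups which are not defined over $\Q_\ell$, we restrict scalars from a totally real field.

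\section{Two elliptic examples}

We first check that Theorem~\ref{thm:optimal} cannot be improved.

Let $E/K$ have complex multiplication, defined over $K$, by the ring of integers $\cO_k$ of an imaginary quadratic field $k$. Put $A=E^g$, and let $N$ be a product of distinct primes which split in $k$. Galois acts on $E[N]$ through $(\cO_k/N)^\times$. Hence it acts through $(\Z/N)^\times$ over an extension $L$ of degree
\[
D\le\prod_{\ell\mid N}(\ell-1).
\]
Every endomorphism of the group $A[N]$ commutes with $\Gal_L$, so the integer $n$ in (a) is divisible by $N$.

Identify $TE$ with $\cO_k\otimes\widehat\Z$. The sublattice $(\Z+N\cO_k)\otimes\widehat\Z$ is $\Gal_L$-stable, and defines an $L$-isogeny $\varphi:E'\to E$ of degree $N$. Any homomorphism $E'\to E$ is given by an $\alpha\in k$ with $\alpha(\Z+N\cO_k)\subseteq\cO_k$. Thus $\alpha\in\cO_k$, and the homomorphism factors through $\varphi$. It follows that every isogeny $(E')^g\to A$ has degree at least $N^g$. The ratio $N/\prod_{\ell\mid N}(\ell-1)$ is unbounded, so (a) and (c) are false with $\varepsilon=0$.

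For (b), let $E$ have no complex multiplication. For large $\ell$ the Galois image on $E[\ell]$ is $\GL_2(\F_\ell)$ \cite{Ser72}. Over the field of definition of a line, which has degree $\ell+1$, the module $E^g[\ell]$ is not semisimple. So the exponent $1$ is optimal in (b) as well.

\section{Lattices and volumes}

We begin with a statement in commutative algebra. For $k=(k_1,\dots,k_d)\in\Z_{\ge0}^d$, write $|k|_s=k_1+\dots+k_s$.

\begin{lemma}\label{lem:graded}
Let $\fa$ be a vector space over a field, with basis $Z_1,\dots,Z_d$. Let $N$ be a finite dimensional graded $\Sym(\fa)$-module generated by its degree zero part $N_0$. Suppose that $\fa$ is spanned by elements $X$ with $X^2N=0$. Then $N$ has a basis of elements $Z_1^{k_1}\cdots Z_d^{k_d}v$, with $v\in N_0$, such that for every $s\le d$:
\begin{enumerate}[label=\upshape(\roman*)]
\item $|k|_s\le s$ for each element of the basis;
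\item the average of $|k|_s$ over the basis is at most $s/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that in a homogeneous basis of $N$, the degrees are at most $d$ and have average at most $d/2$. It suffices to check this for one such basis.

Choose a basis $X_1,\dots,X_d$ of $\fa$ with $X_j^2N=0$, and a basis $(v_i)$ of $N_0$. For $J\subseteq\{1,\dots,d\}$ put $X_J=\prod_{j\in J}X_j$. The vectors $X_Jv_i$ span $N$. Order them first by $i$ and then by $\sum_{j\in J}2^j$, and discard each one which lies in the span of its predecessors. What remains is a homogeneous basis.

If $X_Jv_i$ is discarded and $j\notin J$, then multiplying the relation by $X_j$ shows that $X_{J\cup\{j\}}v_i$ is discarded too. So for each $i$, the sets $J$ which remain form a family closed under taking subsets. Each $j$ belongs to at most half of the members of such a family. This proves the claim.

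Now we use induction on $d$, the case $d=0$ being trivial. Each quotient $Z_d^jN/Z_d^{j+1}N$ is a graded module over $\Sym(\fa/\langle Z_d\rangle)$, generated by the image of $Z_d^jN_0$. After a shift of degrees it satisfies the hypotheses of the lemma. Take the bases given by induction and lift them to $N$. We obtain a homogeneous basis of the required form which satisfies (i) and (ii) for $s<d$. For $s=d$, the number $|k|_d$ is the degree, and the claim applies.
\end{proof}

Let $\cO$ be a discrete valuation ring with uniformizer $\varpi$, and let $\fa$ be a Lie subalgebra of a matrix algebra over $\cO$. We call $\fa$ \emph{quadratic} if it has an $\cO$-basis of elements $X$ with $X^2\in\cO X$. We write $\cA$ for the associative $\cO$-algebra generated by $\fa$.

\begin{lemma}\label{lem:lattice}
Let $\fa$ be quadratic, and let $\fb\subseteq\fa$ be a submodule with $\length(\fa/\fb)=a<\infty$. Let $M$ be an $\cA$-module which is free of rank $r$ over $\cO$. Let $N\subseteq M$ be an $\cO$-submodule with $\fb N\subseteq N$ and $\cA N=M$. Then
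\[
\varpi^aM\subseteq N\qquad\text{and}\qquad\length(M/N)\le ra/2.
\]
\end{lemma}

\begin{proof}
Choose a basis $Z_1,\dots,Z_d$ of $\fa$ such that the $\varpi^{a_i}Z_i$ form a basis of $\fb$, with $a_1\ge\dots\ge a_d\ge a_{d+1}:=0$. Thus $a=\sum a_i$.

Filter $M/\varpi M$ by the images of $N+\fa N+\dots+\fa^jN$. Commutators of elements of $\fa$ lie in $\fa$, and so do the squares of the elements of a quadratic basis. Hence the associated graded module is a module over $\Sym(\fa/\varpi\fa)$ to which Lemma~\ref{lem:graded} applies. By Nakayama's lemma, $M$ has an $\cO$-basis of elements $e=Z_1^{k_1}\cdots Z_d^{k_d}v$, with $v\in N$, satisfying (i) and (ii).

Since $\fb N\subseteq N$, we have $\varpi^{w(e)}e\in N$, where
\[
w(e)=\sum_ik_ia_i=\sum_s(a_s-a_{s+1})\,|k|_s.
\]
As $\sum_s(a_s-a_{s+1})s=a$, each $w(e)$ is at most $a$ by (i), and their average is at most $a/2$ by (ii).
\end{proof}

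The next lemma bounds a volume uniformly in $\ell$ and in the order $S$.

\begin{lemma}\label{lem:volume}
Let $H\subseteq\GL_{m,\Q_\ell}$ be a connected algebraic group whose closure in the space of matrices has degree $\delta$. Let $U\subseteq H(\Q_\ell)$ be a compact open subgroup, let $S$ be its $\Z_\ell$-span, and put $\fh=S\cap\Lie H$. Then $\fh$ is a lattice in $\Lie H$, and $\vol_\fh(U)\le2^{m^2}\delta$.
\end{lemma}

\begin{proof}
Since $U$ is Zariski dense in $H$, both $H$ and $\Lie H$ lie in $S\otimes\Q_\ell$. So $\fh$ is a lattice. Put $d=\dim H$, and choose coordinates $S\cong\Z_\ell^r$, where $r\le m^2$.

For $u\in U$ we have $uS=S$. Hence the tangent space $u\Lie H$ meets $S$ in $u\fh$, which is a direct summand of $S$. So some projection $\pi:\Z_\ell^r\to\Z_\ell^d$ onto $d$ of the coordinates maps $u\fh$ isomorphically onto $\Z_\ell^d$.

Let $U_\pi$ be the open set of those $u$ for which a given $\pi$ has this property. The map $\pi:U_\pi\to\Z_\ell^d$ is a local isomorphism, and it locally carries $\vol_\fh$ to the standard measure. The points in one of its fibers are isolated points of a linear section of $H$, so there are at most $\delta$ of them by B\'ezout's theorem. Thus $\vol_\fh(U_\pi)\le\delta$. There are at most $2^r$ projections.
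\end{proof}

\section{The optimal exponents}

Fix $A/K$ as in Theorem~\ref{thm:optimal}. We collect what we need about its Galois image.

\begin{theorem}\label{thm:input}
There is a finite Galois extension $K'/K$ with the following properties. Put $U_\ell=\rho_\ell(\Gal_{K'})$, and let $G_\ell$ be its Zariski closure in $\GL(V_\ell A)$.
\begin{enumerate}[label=\upshape(\roman*)]
\item \emph{(Serre \cite{Ser00}, Faltings \cite{Fal83}, Bogomolov \cite{Bog80})} Each $G_\ell$ is connected and reductive, and $U_\ell$ is open in $G_\ell(\Q_\ell)$.
\item \emph{(Serre \cite{Ser13})} The group $\rho(\Gal_{K'})$ has finite index in $\prod_\ell U_\ell$.
\item \emph{(Pink \cite[Thms.~3.18 and 5.10]{Pin98})} Over $\overline\Q_\ell$, the group $G_\ell$ is generated by the images of cocharacters whose weights on $V_\ell A$ lie in $\{0,1\}$.
\item \emph{(Serre, Wintenberger \cite{Win02}, Zywina \cite[Thm.~1.2]{Zyw19})} For large $\ell$, the closure $\cG_\ell$ of $G_\ell$ in $\GL(T_\ell A)$ is reductive over $\Z_\ell$, and $[\cG_\ell(\Z_\ell):U_\ell]$ is bounded independently of $\ell$.
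\end{enumerate}
\end{theorem}

Write $R_\ell=R_{K',\ell}$ and $\fg_\ell=\Lie G_\ell\cap\End(T_\ell A)$.

\begin{lemma}\label{lem:quadratic}
For every $\ell$ there are a finite extension of $\Q_\ell$ with ring of integers $\cO$, a quadratic Lie subalgebra $\fa\subseteq\fg_\ell\otimes\cO$ of finite index, and an integer $c_\ell\ge0$, such that $\ell^{c_\ell}R_\ell\subseteq\cA$. We may take $c_\ell=0$ for almost all $\ell$. Moreover, the degree of the closure of $G_\ell$ in $\End(V_\ell A)$ is bounded in terms of $g$.
\end{lemma}

\begin{proof}
Let $T$ be a maximal torus of $G_\ell$ over $\overline\Q_\ell$. Let $\Sigma\subseteq X_*(T)$ be the set of cocharacters with weights in $\{0,1\}$. It is stable under the Weyl group.

By (iii), $\Sigma$ spans the rational cocharacter space of the abelianization, and every simple factor has a root $\alpha$ with $\langle\alpha,\mu\rangle\ne0$ for some $\mu\in\Sigma$. The span of $\Sigma$ then contains $\mu-s_\alpha\mu$, hence $\alpha^\vee$, hence all the coroots of that factor. So $\Sigma$ spans $X_*(T)\otimes\Q$.

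For $\mu\in\Sigma$, the operator $d\mu\in\Lie T$ is idempotent. For any root $\alpha$, some $\mu\in\Sigma$ has $\langle\alpha,\mu\rangle\neq0$. A root vector $X_\alpha$ shifts the weights of this $\mu$ by a nonzero amount, so $X_\alpha^2=0$. Thus, over a finite extension of $\Q_\ell$, the Lie algebra of $G_\ell$ has a basis $X_1,\dots,X_d$ with $X_i^2\in\{0,X_i\}$.

The polynomial map $(t_i)\mapsto\prod_i(1+t_iX_i)$ takes values in the closure of $G_\ell$, and it is dominant because it is \'etale at the origin. Its coordinates have degree at most $d\le4g^2$. So the closure of $G_\ell$ has degree at most $d^d$.

For large $b$, the module $\fa=\bigoplus_i\cO\ell^bX_i$ is a quadratic Lie subalgebra of $\fg_\ell\otimes\cO$. Since $G_\ell$ is connected, $\cA$ and $R_\ell\otimes\cO$ span the same algebra over the fraction field. This gives an integer $c_\ell$.

Now let $\ell>(2g)!$ be so large that $\cG_\ell$ is reductive. Choose $\cO$ over which $\cG_\ell$ has a split maximal torus $\cT$, and take $\fa=\fg_\ell\otimes\cO=\Lie\cG_{\ell,\cO}$. Diagonalizing $\cT$ embeds $X_*(\cT)$ in $\Z^{2g}$, and the elements of $\Sigma$ become vectors with entries in $\{0,1\}$. A maximal independent subset of $\Sigma$ spans a subgroup of $X_*(\cT)$ whose index divides a nonzero minor of these vectors. This index is at most $(2g)!$, so it is prime to $\ell$. Hence the corresponding $d\mu$, together with generators $X_\alpha$ of the root spaces, form a quadratic basis of $\fa$.

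The set $\Sigma$ separates the weights of $\cT$, so the projector onto each weight space is a product of operators $d\mu$ and $1-d\mu$. Thus $\cA$ contains $\cT(\cO)$. It also contains the root subgroups $1+\cO X_\alpha$. These subgroups generate $\cG_\ell(\cO)$, as $\cO$ is local. So $R_\ell\subseteq\cA$.
\end{proof}

\begin{proposition}\label{prop:local}
There is a constant $C\ge1$ with the following property. Let $\ell$ be a prime, $U'\subseteq U_\ell$ an open subgroup, and $S$ its $\Z_\ell$-span. Then there is a power $I_\ell$ of $\ell$ such that
\[
I_\ell\le C\,[U_\ell:U'],\qquad I_\ell R_\ell\subseteq S,\qquad[R_\ell\Lambda:\Lambda]\le I_\ell^{\,g}
\]
for every $U'$-stable lattice $\Lambda\subseteq V_\ell A$.
\end{proposition}

\begin{proof}
Put $\fh=S\cap\Lie G_\ell$ and $i=[\fg_\ell:\fh]$. For large $\ell$ we have
\[
\vol_{\fg_\ell}(\cG_\ell(\Z_\ell))=|\cG_\ell(\F_\ell)|\,\ell^{-\dim G_\ell}\ge(1-1/\ell)^{\dim G_\ell}.
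\]
So by (i) and (iv) there is a $v_0>0$ with $\vol_{\fg_\ell}(U_\ell)\ge v_0$ for all $\ell$. Lemmas~\ref{lem:volume} and~\ref{lem:quadratic} give a constant $C_0=C_0(g)$ with $\vol_{\fg_\ell}(U')=\vol_\fh(U')/i\le C_0/i$. Therefore
\begin{equation}\label{eq:index}
i\le C_0v_0^{-1}\,[U_\ell:U'].
\end{equation}

Take $\cO$, $\fa$ and $c_\ell$ from Lemma~\ref{lem:quadratic}, and put $\fb=\fa\cap(S\otimes\cO)$. Then $\fa/\fb$ embeds in $(\fg_\ell/\fh)\otimes\cO$, so its length is at most the $\varpi$-adic valuation of $i$. We apply Lemma~\ref{lem:lattice} twice.

With $M=\cA$ and $N=\cA\cap(S\otimes\cO)$, it gives $i\cA\subseteq S\otimes\cO$. Hence $\ell^{c_\ell}iR_\ell\subseteq S$.

With $N=\Lambda\otimes\cO$ and $M=\cA N$, which has rank $2g$, it shows that $\length(M/N)$ is at most the valuation of $i^g$. As $R_\ell\Lambda\subseteq\ell^{-c_\ell}M$, we get $[R_\ell\Lambda:\Lambda]\le\ell^{2gc_\ell}i^g$.

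So $I_\ell=\ell^{2c_\ell}i$ satisfies the last two conditions. It satisfies the first by \eqref{eq:index}, since $c_\ell=0$ for almost all $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
Implied constants depend on $A$, $K$ and $\varepsilon$. Put $L'=LK'$ and $D_\ell=[U_\ell:\rho_\ell(\Gal_{L'})]$. By (ii), $\prod_\ell D_\ell\ll D$.

Apply Proposition~\ref{prop:local} to $U'=\rho_\ell(\Gal_{L'})$, taking $I_\ell=1$ whenever $D_\ell=1$, and put $I=\prod_\ell I_\ell$. Then $I\ll C^{\omega(I)}D$. Since $C^{\omega(I)}\ll_\eta I^\eta$ for every $\eta>0$, we obtain
\[
I\ll D^{1+\varepsilon/g}.
\]

Let $K_0=L\cap K'$. There are only finitely many possibilities for this field. As $K'/K$ is Galois, $\Gal_{K_0}=\Gal_{K'}\cdot\Gal_L$, and so $R_{K_0}=R_{K'}R_L$. Consequently
\begin{equation}\label{eq:global}
I\,R_{K_0}\subseteq R_L,\qquad[R_{K_0}\Lambda:\Lambda]=[R_{K'}\Lambda:\Lambda]\le I^g
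\end{equation}
for every $\Gal_L$-stable open subgroup $\Lambda\subseteq TA$.

We now use Faltings' theorem over the fields $K_0$, in the form given in \cite{MW95}. There is an integer $n_0$ which kills the cokernel of $\End_{K_0}(A)\to\End_{\Gal_{K_0}}(A[m])$ for all $m$ and all $K_0$, and such that $A[\ell]$ is semisimple over each $K_0$ when $\ell\nmid n_0$. Put $n=n_0I$.

(a) Let $\psi\in\End(A[m])$ commute with $\Gal_L$. By \eqref{eq:global} it commutes with $IR_{K_0}$, so $I\psi$ commutes with $\Gal_{K_0}$. Hence $n\psi$ comes from $\End_{K_0}(A)\subseteq\End_L(A)$.

(b) If $\ell\nmid n$, then $R_{L,\ell}=R_{K_0,\ell}$, and $A[\ell]$ is a semisimple module over this ring.

(c) Choose an $L$-isogeny $f:B\to A$, and put $\Lambda=f(TB)$. The lattice $R_{K_0}\Lambda\subseteq TA$ is $\Gal_{K_0}$-stable, so it is the Tate module of an abelian variety $B^+$ which is $K_0$-isogenous to $A$. The map $f$ factors through an $L$-isogeny $B\to B^+$, whose degree is at most $I^g$ by \eqref{eq:global}. The $K_0$-isogeny class of $A$ is finite, so there is a $K_0$-isogeny $B^+\to A$ of bounded degree. The composite $B\to A$ has degree $\ll D^{g+\varepsilon}$. For the opposite direction, apply this result to $A^\vee$ and $B^\vee$, and dualize.

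The optimality assertions were proved in Section~3.
\end{proof}

\section{Shimura varieties}

We keep the notation of Theorem~\ref{thm:shimura}, and write $\rho_\ell$ for the $\ell$-component of $\rho_x$. We are free to enlarge $K$ and to shrink $\cK$, so we assume that $\cK=\prod_p\cK_p$.

Put $S=\Sh_\cK(G,X)_K$. Let $S^*$ be its Baily--Borel compactification, and $\bar S$ a smooth projective toroidal compactification with normal crossings boundary. The adjoint representation defines a filtered flat bundle $\cV$ on $S$, with $\gr^1\cV=\Omega^1_S$ and $\gr^{-1}\cV=T_S$. Set
\[
\cL=\det\gr^1\cV\otimes(\det\gr^{-1}\cV)^{-1}=K_S^{\otimes2}.
\]
A power of $\cL$ extends to an ample line bundle on $S^*$, compatibly with Hecke correspondences. Its pullback to $\bar S$ is the same power of the canonical extension of $\cL$ \cite{Mum77}.

\topic{Heights} At finite places, we give $\cL$ the norms $\|\cdot\|_v$ coming from an integral model of this ample bundle. At infinite places we use the Bergman metric. This makes sense because every conjugate of $S$ is again a Shimura variety \cite{Mil83}. The Bergman metric is invariant under Hecke correspondences, and has logarithmic singularities along the boundary \cite{Mum77}. For $y\in S(K)$ and $0\ne s\in\cL_y$, put
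\[
\mathrm{ht}(y)=-\sum_v[K_v:\Q_v]\log\|s\|_v.
\]
By \cite[Lemma~3]{Fal83}, only finitely many points of $S(K)$ have height below a given bound.

For each prime $p$, fix a $\cK_p$-stable lattice $\Lambda_p\subseteq\fg\otimes\Q_p$. It defines a $\Z_p$-local system $\V_p$ on $S$. We use the following consequence of the work of Diao, Lan, Liu and Zhu \cite[Thm.~5.3.1]{DLLZ23}. For this formulation see \cite[\S4.4]{BP21} or \cite[Thm.~4.2.1]{RC22}.

\begin{theorem}\label{thm:DLLZ}
Let $v\mid p$ be a place of $K$. The local system $\V_p$ is de Rham at $v$, with associated filtered bundle $\cV$. On the pro-Kummer-\'etale site of $\bar S$ over $\mathbb C_p$, the sheaf $\V_p\otimes\widehat\cO$ has a Hodge--Tate filtration with graded pieces $\gr^i\cV^{\mathrm{can}}\otimes\widehat\cO(-i)$, where $\cV^{\mathrm{can}}$ is the canonical extension. These identifications are compatible with Hecke correspondences. At a point of $S(K_v)$, the filtration is the one given by the Hodge--Tate decomposition of the stalk.
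\end{theorem}

Fix a generator of $\Z_p(1)$. For $y\in S(K_v)$, the lattice $\V_{p,y}$ defines a norm on $\V_{p,y}\otimes\mathbb C_p$. This induces norms on the graded pieces, and hence a norm $\|\cdot\|'_v$ on $\cL_y$.

\begin{lemma}\label{lem:compare}
The function $\log(\|\cdot\|'_v/\|\cdot\|_v)$ is bounded on $S(K_v)$.
\end{lemma}

\begin{proof}
The space $\bar S$ is quasi-compact. So it is covered by finitely many affinoid perfectoid objects of the pro-Kummer-\'etale site on which $\V_p$ and the bundles $\gr^i\cV^{\mathrm{can}}$ are trivial and the Hodge--Tate filtration splits. On each of them, a basis of $\V_p$ and a basis lifted from the $\gr^i\cV^{\mathrm{can}}$ differ by an invertible matrix of functions. This matrix and its inverse are bounded.
\end{proof}

If $W$ is a Hodge--Tate representation of $\Gal_{K_v}$, write $t_v(W)$ for the sum of its Hodge--Tate weights.

\begin{lemma}\label{lem:purity}
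If $W$ is a subquotient of the $\Gal_K$-module $\fg\otimes\Q_\ell$, then $\sum_{v\mid\ell}[K_v:\Q_\ell]\,t_v(W)=0$.
\end{lemma}

\begin{proof}
Let $S^0$ be the component of $S$ through $x$. It is geometrically connected. On $S^0$, the local system $\V_\ell\otimes\overline\Q_\ell$ is the direct sum of the local systems attached to the simple ideals of $\fg\otimes\overline\Q_\ell$. Each of these has trivial determinant, and is geometrically irreducible by the Borel density theorem.

A geometrically irreducible local system extends to a smooth model of $S^0$ over $\cO_K[1/N]$ for some $N$ \cite[Prop.~6.1]{Pet23}. Enlarge $N$ so that $x$ is integral and the model has a relative normal crossings compactification. By tame specialization, the summands stay irreducible on each special fiber (cf.\ \cite[\S2]{KP25}). On a smooth variety over a finite field, an irreducible local system with trivial determinant is pure of weight $0$ (\cite[Prop.~VII.7]{Laf02}, \cite{Del12}). Hence $W$ is unramified and pure of weight $0$ at almost all places.

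The same then holds for the determinant of $\mathrm{Ind}_K^\Q W$. This is a Hodge--Tate character of $\Gal_\Q$, and its Hodge--Tate weight is the sum in the statement. Up to a character of finite order it is the corresponding power of the cyclotomic character. Purity forces the exponent to be $0$.
\end{proof}

\begin{proposition}\label{prop:parabolic}
If a parabolic subgroup $P\subseteq G_{\overline\Q_\ell}$ contains $\rho_\ell(\Gal_K)$, then it contains $M$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to $P$ defined over $\Q_\ell$.} Let $E/\Q_\ell$ be a finite extension over which $P$ is defined. Choose a totally real field $F$ with a completion isomorphic to $E$. The diagonal map $G\to G'=\Res_{F/\Q}G_F$ is an embedding of adjoint Shimura data. The image of $x$ has the same Mumford--Tate group and the same Galois representation, embedded diagonally.

The group $G'_{\Q_\ell}$ has $\Res_{E/\Q_\ell}G_E$ as a direct factor. The preimage of $\Res_{E/\Q_\ell}P$ is a parabolic subgroup of $G'_{\Q_\ell}$. It contains the Galois image, and it contains $M$ only if $P$ does. So we may assume that $P$ is defined over $\Q_\ell$.

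\emph{Step 2: a sequence of rational points.} Choose a cocharacter $\lambda$ over $\Q_\ell$ such that $P$ is the stabilizer of the filtration $W_j=\bigoplus_{i\le j}\fg_i$, where $\fg_i\subseteq\fg\otimes\Q_\ell$ is the weight $i$ space of $\lambda$. Put $b=\lambda(\ell)$. For $p\in P(\Q_\ell)$, the sequence $b^{-n}pb^n$, $n\ge0$, is bounded. For $p\in G(\Q_\ell)\smallsetminus P(\Q_\ell)$, it has no bounded subsequence.

The elements $p\in P(\Q_\ell)$ with $b^{-n}pb^n\in\cK_\ell$ for all $n\ge0$ form an open subgroup. After enlarging $K$, this subgroup contains the image of $\rho_\ell$. Then all the points $x_n=[h,b^n]$ lie in $S(K)$.

Consider the Hecke correspondence $S\leftarrow S'\to S$ of $b$, where $S'$ has level $\cK\cap b\cK b^{-1}$. The point $[h,b^n]$ of $S'$ is $K$-rational, and maps to $x_n$ and $x_{n+1}$. The two pullbacks of $\cL$ to $S'$ are canonically isomorphic. So a nonzero $s_0\in\cL_{x_0}$ is carried to nonzero elements $s_n\in\cL_{x_n}$.

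\emph{Step 3: the heights are bounded.} The isomorphism between the two pullbacks extends to the Baily--Borel compactification of $S'$, after taking a power. It therefore respects the model norms outside a finite set of places. For $v$ outside this set, and for infinite $v$, the norm $\|s_n\|_v$ does not depend on $n$.

For any finite place $v\nmid\ell$, the correspondence respects the lattices $\V_p$, so $\|s_n\|'_v$ does not depend on $n$. By Lemma~\ref{lem:compare}, $\log\|s_n\|_v$ is bounded.

Let $v\mid\ell$. The correspondences identify the stalk $\V_{\ell,x_n}$ with the lattice $b^n\Lambda_\ell$ in the fixed Galois module $\fg\otimes\Q_\ell$. Choose a basis of $\fg\otimes\mathbb C_\ell$ which splits both $W_\bullet$ and the Hodge--Tate filtration. Write $j(e)$ for the degree of a basis vector $e$ in $W_\bullet$.

The resulting splitting of $W_\bullet$ differs from $\bigoplus\fg_i$ by a unipotent automorphism $u$ which preserves $W_\bullet$. Both $b^{-n}ub^n$ and its inverse are bounded for $n\ge0$. Hence, uniformly in $n$, the norm defined by $b^n\Lambda_\ell$ is equivalent to the norm for which the vectors $\ell^{nj(e)}e$ are orthonormal.

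The $W_j$ are Galois-stable, so the filtration induced on $W_j/W_{j-1}$ is its own Hodge--Tate filtration. By the definition of $\cL$ and Lemma~\ref{lem:compare},
\[
\log\|s_n\|_v=\pm\,n\log\ell\sum_jj\,t_v(W_j/W_{j-1})+O(1),
\]
where the sign depends only on conventions. Multiply by $[K_v:\Q_\ell]$ and sum over $v\mid\ell$. By Lemma~\ref{lem:purity}, the terms linear in $n$ cancel. So $\mathrm{ht}(x_n)$ is bounded.

\emph{Step 4: conclusion.} There is an $n_0$ such that $x_n=x_{n_0}$ for infinitely many $n$. For each such $n$ there is a $\gamma_n\in G(\Q)$ which fixes $h$ and satisfies $\gamma_nb^n\in b^{n_0}\cK_\ell$ in $G(\Q_\ell)$. The centralizer of $\gamma_n$ is a $\Q$-group through which $h$ factors, so it contains $M$. For $m\in M(\Q_\ell)$, the elements
\[
b^{-n}mb^n=(\gamma_nb^n)^{-1}m\,(\gamma_nb^n)
\]
are therefore bounded along our sequence of $n$. Thus $M(\Q_\ell)\subseteq P(\Q_\ell)$. As $M$ is connected, $M(\Q_\ell)$ is Zariski dense in it.
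\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shimura}]
We work over $\overline\Q_\ell$. Let $H\subseteq M$ be the identity component of the Zariski closure of $\rho_\ell(\Gal_K)$. Applying Proposition~\ref{prop:parabolic} over a finite extension of $K$, we see that every parabolic subgroup of $G$ which contains $H$ contains $M$. For a cocharacter $\lambda$ of $G$, let $P_\lambda$ be the associated parabolic subgroup.

(b) Suppose that $H$ has a nontrivial unipotent radical. By the Borel--Tits theorem, it lies in a proper parabolic subgroup of the reductive group $M$. This subgroup has the form $M\cap P_\lambda$ for a cocharacter $\lambda$ of $M$. Then $P_\lambda$ contains $H$ but not $M$, a contradiction. So $H$ is reductive, which gives (b).

(a) By (b), the group $Z=Z_G(H)^0$ is reductive, so it is generated by the images of its cocharacters. For each such cocharacter $\lambda$, we have $H\subseteq P_\lambda\cap P_{-\lambda}$. Hence $M\subseteq P_\lambda\cap P_{-\lambda}=Z_G(\lambda)$. It follows that $Z$ commutes with $M$. So $H$ and $M$ have the same invariants in $\fg\otimes\overline\Q_\ell$, and the Galois invariants lie between the two.
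\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:special}]
If $x$ is special, then $M$ is a torus and the Galois image is virtually abelian. Conversely, if the Galois image is virtually solvable, then $H$ lies in a Borel subgroup of $G$. By Proposition~\ref{prop:parabolic} so does $M$. Being connected, reductive and solvable, $M$ is a torus.
\end{proof}

\end{document}
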